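\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Ort}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fP}{\mathfrak{P}}
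\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\title[Theta correspondence along a cuspidal line]{Theta correspondence along a cuspidal line: Howe duality and the Adams conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theta correspondence adds a summand $\chi\otimes S_\alpha$ to an Arthur parameter, where $\chi$ is a quadratic character. Ginzburg and Jiang proposed kernels that should do the same with $\chi$ replaced by a self-dual cuspidal representation $\rho$ of $\GL_d$. For $p$-adic orthogonal groups and every self-dual supercuspidal $\rho$ with $d$ even, we prove that these kernels satisfy Howe duality. We determine the lifts of all supercuspidal representations, and we prove the Adams conjecture in an explicit range which includes all tempered parameters.
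\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The theta correspondence is the main explicit source of representations in Arthur packets, but it acts on only a small part of an Arthur parameter. In this paper we develop, for orthogonal groups, a local theory which acts on the other parts.

Let $F$ be a nonarchimedean local field of characteristic zero. The classical theory starts from the Weil representation of a symplectic--orthogonal dual pair. An irreducible representation $\pi$ of one member has a big theta lift $\Theta(\pi)$ to the other. Kudla \cite{Ku} showed that $\Theta(\pi)$ has finite length. Howe duality, proved by Waldspurger \cite{W1} and by Gan and Takeda \cite{GT}, says that a non-zero $\Theta(\pi)$ has a unique irreducible quotient $\theta(\pi)$, and that $\theta(\pi)$ determines $\pi$.

Adams \cite{Ad} predicted that, up to a twist, $\theta$ takes the Arthur packet of $\psi$ to that of $\psi\oplus\chi\otimes S_1\otimes S_\alpha$. Here $\chi$ is a quadratic character and $S_\alpha$ is the irreducible $\alpha$-dimensional representation of $\SL_2(\mathbb C)$. M\oe glin \cite{M1} proved this for large $\alpha$, and Baki\'c and Hanzer \cite{BH} found exactly when it holds. They also showed how to use theta lifts to add and remove summands of a parameter. That method has a built-in limit: the summands $\rho\otimes S_a\otimes S_b$ with $\dim\rho>1$ are merely carried along.

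A way past this limit was proposed, in the global setting, by Ginzburg \cite{Gi} and Jiang \cite{Ji}. We describe its local form. Let $\rho$ be a self-dual supercuspidal representation of $\GL_d(F)$ with $d$ even, and let $U$ and $V$ be quadratic spaces with
\[
\dim V-\dim U=d\alpha .
\]
The group $\Ort(U)\times\Ort(V)$ is the reductive centralizer of a nilpotent element with Jordan blocks of sizes $d-1$ and $1$ in a larger orthogonal group. Under conditions on parity and discriminants, the larger group has a representation $\Sigma$ with Arthur parameter $\rho\otimes S_1\otimes S_{\dim U+\alpha}$. The generalized Whittaker module of $\Sigma$ for this nilpotent element is a representation $\Omega$ of $\Ort(U)\times\Ort(V)$. Using $\Omega$ in place of the Weil representation, one obtains a big lift $\Theta_\alpha(\pi)$.

Jiang's conjecture on endoscopy correspondences \cite[Conjecture 1.2]{Ji} asserts that when two discrete automorphic representations are paired by the global kernel, the first has parameter $\psi$ if and only if the second has parameter $\psi\boxplus(\rho,\alpha)$. It raises three local questions.
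\begin{itemize}
\item[1)] When does a supercuspidal representation first occur, and what is its lift?
\item[2)] Does $\Omega$ satisfy Howe duality?
\item[3)] Does the lift take the packet of $\psi$ to that of $\psi_\alpha=\psi\oplus\rho\otimes S_1\otimes S_\alpha$?
\end{itemize}
We answer the first two, and the third in an explicit range. Section \ref{sec_results} has the precise statements. For fixed $U$, the possible spaces $V$ lie in two Witt towers.

\begin{thmA}[Theorem \ref{thmA}]
Let $\pi$ be supercuspidal with $L$-parameter $\phi$. Its first occurrences in the two towers satisfy $\alpha^++\alpha^-=2$, and all its non-zero big lifts are irreducible. The first lift is supercuspidal. Its parameter is obtained from $\phi$ by adding or removing $\rho\otimes S_{|\alpha^\pm|}$, and its place in the $L$-packet is given by root numbers.
\end{thmA}

If the residue characteristic is odd, every self-dual supercuspidal representation of a general linear group is either a quadratic character or has even degree \cite{Pr}. In that case Theorem A constructs \emph{every} supercuspidal representation of an orthogonal group from one whose parameter involves only quadratic characters (Corollary \ref{cor_all}). The latter are the representations within reach of the classical correspondence.

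Our main result concerns arbitrary irreducible representations.

\begin{thmA}[Theorem \ref{thmB}]
Howe duality holds for $\Omega$, for all $\alpha\geq0$. That is, $\Theta_\alpha(\pi)$ has finite length; if non-zero, it has a unique irreducible quotient $\theta_\alpha(\pi)$; and $\theta_\alpha(\pi)$ determines $\pi$.
\end{thmA}

\noindent Finally, we prove

\begin{thmA}[Theorem \ref{thmC}]
Let $\alpha\geq0$, and suppose that $b-a\leq\alpha$ for each summand $\rho\otimes S_a\otimes S_b$ of $\psi$. Then the packet of $\psi_\alpha$ consists exactly of the non-zero lifts $\theta_\alpha(\pi)$ of the members of the packet of $\psi$, taken over all pure inner forms.
\end{thmA}

\noindent The hypothesis holds for all $\alpha\geq 0$ if $\psi$ is tempered, and for all $\psi$ if $\alpha$ is large. The conclusion can fail when $b-a=\alpha+1$ (Example \ref{ex_sharp}).

We now explain the proofs. The representation $\Omega$ has no Schr\"odinger model, so we work from the fact that $x^d=0$ on the wave front set of $\Sigma$. We deform the grading which defines the Whittaker module, a technique due to Gomez, Gourevitch and Sahi \cite{GGS} that systematizes the root exchange of \cite{GRS}. The main technical point is that an endomorphism which factors through a free $F[t]/(t^d)$-module never obstructs such a deformation. This yields a Kudla filtration for $\Omega$ on both sides.

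For Theorem A we transport reducibility points through this filtration, and we combine a see-saw identity with the local Gross--Prasad theorem. Both devices have classical precedents; see \cite{MS} and \cite{AG2}. The proof of Howe duality in \cite{GT} uses the doubling see-saw, for which we have no counterpart. We show instead that $\Theta_\beta$ is exact and preserves irreducibility for $\beta\gg0$, and we recover all lower lifts from this one. Descending from a very high lift is the strategy of \cite{M1} and \cite{BH}, where Howe duality is an input; here it proves Howe duality. Theorem C then follows from the linearity of endoscopic transfer.

We use Arthur's classification \cite{Ar} and the theorems built on it which are listed in Section \ref{sec_prelim}, and our results are conditional to the same extent as these are. For non-quasi-split groups, Theorem C relies on M\oe glin's packets, as \cite{BH} does.

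We mention some related work. For $d=2$ the construction is the orthogonal analogue of Ikeda's Miyawaki lift \cite{Ik}, whose local theory was studied by Atobe \cite{At}; see also \cite{It}. Hou \cite{Ho} studies twisted Jacquet modules of representations induced from Speh representations. We know of no published proof of Howe duality in general rank for a supercuspidal $\rho$ with $d>1$. Recent work on the Adams conjecture and its applications \cite{Ha1,Ha2,Ch,HLL} concerns the Weil representation, for which generic irreducibility of big lifts is due to Chen and Zou \cite{CZ}.

Several questions remain. We prove the conservation relation only for supercuspidal representations. Outside the range of Theorem C, we do not determine the analogue of the threshold $d(\pi,\psi)$ of \cite{BH}. We treat neither symplectic and unitary groups nor odd $d$, and we prove no global statement.

\subsection*{Outline}
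Section \ref{sec_prelim} fixes notation and states the results we quote. Section \ref{sec_results} defines the correspondence and states the theorems, and Section \ref{sec_ex} gives examples. Section \ref{sec_tech} establishes the see-saw identity and the Kudla filtration. Theorems A, B and C are proved in Sections \ref{sec_A}, \ref{sec_B} and \ref{sec_C}.

\section{Preliminaries and Notation}\label{sec_prelim}

\subsection{Groups}
Fix a uniformizer $\varpi$ and a non-trivial additive character $\psi_F$ of $F$. Quadratic spaces are non-degenerate. Two of them are \emph{companions} if they have the same dimension and discriminant. A space has at most two companions up to isometry, itself included. A totally isotropic subspace $X\subset W$ has stabilizer $P(X)=(\GL(X)\times\Ort(W_X))N(X)$, where $W_X=X^\perp/X$.

For odd $m$, let $E_m$ be the quadratic space with basis $v_i$, $|i|\leq\frac{m-1}2$, and $\langle v_i,v_j\rangle=(-1)^i\delta_{i,-j}$. Its orthogonal Lie algebra contains the elements $h:v_i\mapsto iv_i$ and $f:v_i\mapsto v_{i-1}$. These also act on any orthogonal sum of spaces $A\otimes E_m$. We call $(h,f)$ the \emph{standard pair}.

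\subsection{Representations}
All representations are smooth. Irreducible representations of $\Ort(W)$ are self-dual \cite{MVW}. We write $\times$ and $\rtimes$ for normalized induction, $r_X$ for the normalized Jacquet functor of $P(X)$, and $\nu=|\det|$. A representation is supercuspidal if all $r_X$ with $X\neq0$ kill it. Such representations are semisimple, projective and injective. A representation $\tau$ of $\GL_k(F)$ has \emph{exponent} $s\in\mathbb R$ if $\tau\nu^{-s}$ has a unitary central character.

For irreducible supercuspidal $\tau$, let $r_\tau\pi$ be the generalized $\tau$-isotypic component of $r_X\pi$, and let $\tau\otimes\Jac_\tau\pi$ be its semisimplification. The geometric lemma gives
\begin{equation}\label{eq_jac}
\Jac_\tau(\tau\rtimes\pi)=\pi+\tau\rtimes\Jac_\tau\pi\qquad(\tau\not\cong\tau^\vee).
\end{equation}
We use the Langlands classification, Casselman's criterion and the Aubert involution $\pi\mapsto\hat\pi$ for full orthogonal groups \cite{BJ,MT,Ja}.

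Throughout, $\rho$ is a self-dual irreducible supercuspidal representation of $\GL_d(F)$ with $d$ even, and $\chi$ is its central character. We identify supercuspidal representations of general linear groups with their parameters. The product $\rho\nu^x\times\rho\nu^{x+1}\times\dots\times\rho\nu^y$ has a unique irreducible subrepresentation $\zeta(x,y)$ and a unique irreducible quotient $\delta(x,y)$. Put
\[
Z(\alpha,j)=\zeta\left(\tfrac{1-\alpha}2,\tfrac{1-\alpha}2+j-1\right),
\]
a representation of $\GL_{dj}(F)$ of exponent $\frac{j-\alpha}2$.

\subsection{$L$-parameters}
We abbreviate $\tau\otimes S_a$ to $\tau S_a$, and we set $S_0=0$ and $S_{-a}=-S_a$. The following facts are in \cite{Ar,M3,MR,X1,AG1,Mou}.

\begin{enumerate}[(L1)]
\item Up to twist by $\det$, the irreducible tempered representations of the groups $\Ort(W')$, for $W'$ a companion of $W$, correspond bijectively to pairs $(\phi,\eta)$. Here $\phi$ is a tempered parameter of dimension $2\lfloor\dim W/2\rfloor$. It is symplectic if $\dim W$ is odd, and otherwise orthogonal with determinant the discriminant character of $W$. The character $\eta$ of the component group is a $\pm1$-valued function on even-dimensional sums $x$ of constituents of $\phi$ of the same type as $\phi$. Its value on the central element determines $W'$.

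In even dimension the bijection depends on a class $c\in F^\times/F^{\times2}$, and replacing $c$ by $cc'$ multiplies $\eta(x)$ by $(\det x)(c')$. For discrete $\phi$, we have $\pi\cong\pi\otimes\det$ if and only if $W$ and all constituents of $\phi$ have even dimension.

\item The infinitesimal parameter $w\mapsto\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$ is compatible with passing to subquotients of induced representations. It determines $\phi$ among tempered parameters.

\item A \emph{reduction} of $(\phi,\eta)$ is one of the following operations, with $\eta$ carried along:
\begin{itemize}
\item deleting a summand $x+x^\vee$;
\item for discrete $\phi$, deleting a summand $\tau S_a+\tau S_{a-2}$ ($a\geq2$) on which $\eta=1$;
\item for discrete $\phi$, replacing $\tau S_a$ by $\tau S_{a-2}\not\subset\phi$ ($a\geq3$).
\end{itemize}
If a reduction applies, then $\pi\hookrightarrow\tau_1\times\dots\times\tau_k\rtimes\pi_1$, where $\pi_1$ has the reduced parameter and the $\tau_i$ occur in the infinitesimal parameter of the affected summands. If none applies, $\pi$ is supercuspidal.

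\item Let $\pi$ be supercuspidal and $\tau$ self-dual supercuspidal. Let $a(\tau,\pi)$ be the largest $a\geq1$ with $\tau S_a\subset\phi$. If there is none, let it be $-1$ or $0$ according as $\tau$ has the type of $\phi$ or not. For real $s$, the representation $\tau\nu^s\rtimes\pi$ reduces exactly when $2|s|=a(\tau,\pi)+1$.
\end{enumerate}
By (L3), the numbers $a(\tau,\pi)$ determine the parameter of a supercuspidal $\pi$.

\subsection{Bessel models}
Let $W=L\otimes E_m\oplus W'$ with $L$ a line. The standard pair defines the exact Bessel functor $\mathcal B$ from representations of $\Ort(W)$ to those of $\Ort(W')$; it is the functor $J_{h,f}$ of \S\ref{subs_J}. Put
\[
\mu(\pi,\sigma)=\mu(\sigma,\pi)=\dim\Hom_{\Ort(W')}(\mathcal B(\pi)\otimes\sigma,\mathbb C).
\]
This is additive in $\pi$ when $\sigma$ is supercuspidal. It is additive in $\sigma$ when $m=1$ and $\pi$ is supercuspidal, since $\pi|_{\Ort(W')}$ is then projective.

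For even-dimensional self-dual parameters $x,y$ of opposite types, the sign
\[
\varepsilon(x,y)=\varepsilon(\tfrac12,x\otimes y,\psi_F)\,(\det x)(-1)^{\dim y/2}\,(\det y)(-1)^{\dim x/2}
\]
is symmetric and bimultiplicative. The formula for the root number of $\tau S_a\otimes\rho S_\gamma$ gives
\begin{equation}\label{eq_eps}
\varepsilon(x,\rho S_{\gamma+2})=(-1)^{n}\,\varepsilon(x,\rho S_\gamma)\qquad(\gamma\geq0),
\end{equation}
where $n$ is the multiplicity of $\rho S_{\gamma+1}$ in $x$.

Choose $c$ so that the odd space among $W,W'$ equals the even one plus $\langle c\rangle$ in the Witt group; this is how we label the bijections of (L1). We say that tempered representations $T,T'$ in the Witt towers of $W,W'$ are \emph{matched} if $\eta_T=\varepsilon(\cdot,\phi_{T'})$ and $\eta_{T'}=\varepsilon(\cdot,\phi_T)$.

\begin{enumerate}[label=(GP)]
\item Let $I=\tau_1\nu^{s_1}\times\dots\times\tau_k\nu^{s_k}\rtimes T$ be a representation of $\Ort(W)$, with $\tau_i$ and $T$ irreducible tempered and $s_1\geq\dots\geq s_k\geq0$. Let $I'$ be a representation of $\Ort(W')$ of the same form, with tempered part $T'$. Then $\mu(I,I')\leq1$. The sum $\mu(I,I')+\mu(I,I'\otimes\det)$ is non-zero if and only if $T$ and $T'$ are matched. It is at most $1$ if the one among $T,T'$ which lives on an even space is not isomorphic to its twist by $\det$.
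\end{enumerate}
This is the local Gross--Prasad theorem \cite{W2} combined with \cite[Proposition 1.3]{MW2}, restated for full orthogonal groups by Clifford theory; see also \cite{AG1}. In this context we call $I$ a standard module even if some $s_i$ vanish.

\subsection{Arthur packets}
Let $\Pi_\psi(W)$ be the Arthur packet of $\psi$ for $\Ort(W)$. It is stable under twisting by $\det$. Let $\cS_\psi$ be Arthur's stable virtual character, and for an $L$-parameter $\phi$ let $\cS_\phi$ be the stable standard character. We write $\cT_W$ for endoscopic transfer to $\SO(W)$, and we view its values as $\det$-invariant virtual representations of $\Ort(W)$. Below, both summands of a parameter have even dimension, and the second may be zero. We use the following facts \cite{Ar,M2,MR,Pe,X1,X2,Hi}.

\begin{enumerate}[(P1)]
\item $\cT_W(\cS_{\psi_1}\otimes\cS_{\psi_2})=\sum\pm\pi$, summed over $\Pi_{\psi_1\oplus\psi_2}(W)$.
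\item For tempered $\phi_2$, we have $\cT_W(\cS_{\phi_1}\otimes\cS_{\phi_2})=e_W\sum\eta_I(\phi_2)I$. The sum is over the standard modules with parameter $\phi_1+\phi_2$, the character $\eta_I$ is that of the tempered part, and $e_W$ is the Kottwitz sign. Each $\cS_\psi$ is a linear combination of the $\cS_\phi$ with the same infinitesimal parameter.
\item The Aubert involution takes $\Pi_\psi(W)$ to $\Pi_{\hat\psi}(W)$, where $\hat\psi$ is obtained by exchanging the two copies of $\SL_2(\mathbb C)$.
\item Let $\alpha\geq2$ and $\tau=\rho\nu^{(1-\alpha)/2}$. Suppose that no summand $\rho\otimes S_a\otimes S_b$ of $\psi$ has $b-a=\alpha-1$. Then $\Jac_\tau$ kills every member of the packets of $\psi$. Since Jacquet functors are compatible with transfer, $\Jac_\tau\cT_W(\cS_\psi\otimes\cS_{\rho\otimes S_1\otimes S_\alpha})$ is a non-zero multiple of $\cT_{W_X}(\cS_\psi\otimes\cS_{\rho\otimes S_1\otimes S_{\alpha-2}})$, where $\dim X=d$.
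\end{enumerate}

\subsection{Whittaker modules}\label{subs_J}
Let $\fg\subset\End(\VV)$ be the Lie algebra of $\Ort(\VV)$, with the form $\langle x,y\rangle=\frac12\operatorname{tr}(xy)$. A \emph{grading} is a semisimple $h\in\fg$ with rational eigenvalues. Weights, and symbols such as $\fg_{\geq r}$, refer to $\operatorname{ad}h$. Put $\fn_h=\fg_{>1/2}$. Each $\varphi\in\fg_{\geq-1}$ defines a character $\exp x\mapsto\psi_F(\langle\varphi,x\rangle)$ of $\exp\fn_h$. We denote the corresponding functor of unnormalized coinvariants by $J_{h,\varphi}$.

We need the theorem of M\oe glin and Waldspurger \cite{MW1,Va}. Suppose that $f$ lies in a maximal orbit of the local character expansion of an irreducible representation $\Sigma$ of $\SO(\VV)$. Then $J_{h,f}(\Sigma)\neq0$ for every integral grading $h$ for which $f$ has weight $-1$.

\section{The correspondence}\label{sec_results}

\subsection{The kernel}\label{subs_kernel}
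We call a quadratic space $\VV$ \emph{admissible} if it has dimension $db$ and discriminant character $\chi^b$, where $b\geq0$ is odd if $\rho$ is orthogonal and even if $\rho$ is symplectic. By (L1), $\Ort(\VV)$ has a unique discrete series representation $\delta_\VV$ with parameter $\rho S_b$. By (L3), it embeds in
\begin{equation}\label{eq_I}
I_\VV=\rho\nu^{\frac{b-1}2}\times\rho\nu^{\frac{b-3}2}\times\dots\times\rho\nu^{\frac{b+1}2-k}\rtimes\delta_0,
\end{equation}
where $\delta_0$ is supercuspidal with parameter $\rho S_{b-2k}$ and $b-2k\in\{0,1,2\}$. Let $\Sigma_\VV$ be the Langlands quotient of $I_\VV$. It is the Aubert dual of $\delta_\VV$, and $\Sigma_\VV\cong\Sigma_\VV\otimes\det$. The Jacquet modules of $\delta_\VV$ are known \cite{Ta,MT}, and dualizing them gives
\begin{equation}\label{eq_jacSigma}
r_Y\Sigma_\VV=\begin{cases}Z(b,j)\otimes\Sigma_{\VV_Y},&\dim Y=dj,\\0,&d\nmid\dim Y.\end{cases}
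\end{equation}

A pair $(U,V)$ is admissible if $\VV=U\otimes E_{d-1}\oplus V$ is. Its \emph{level} is
\[
\alpha=\frac{\dim V-\dim U}{d}=b-\dim U\in\mathbb Z .
\]
Replacing $U$ or $V$ by a companion preserves admissibility. For fixed $U$, the admissible $V$ lie in two Witt towers, and the level moves in steps of $2$. With $(h,f)$ the standard pair, we define
\[
\Omega_{U,V}=J_{h,f}(\Sigma_\VV)\otimes(\chi\circ\mathrm{sp}_U),
\]
a representation of $\Ort(U)\times\Ort(V)$. Here $\mathrm{sp}_U$ is the spinor norm; this twist keeps $\chi$ out of the formulas. For a representation $\pi$ of $\Ort(U)$, put
\[
\Theta_\alpha(\pi)=(\Omega_{U,V}\otimes\pi)_{\Ort(U)} .
\]
(The analogous lift is indexed by $-\alpha$ in \cite{BH}.) If $\pi$ is irreducible, then $\pi\otimes\Theta_\alpha(\pi)$ is the maximal $\pi$-isotypic quotient of $\Omega_{U,V}$, by self-duality. Since $d-1$ is odd,
\begin{equation}\label{eq_det}
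\Theta_\alpha(\pi\otimes\det)\cong\Theta_\alpha(\pi)\otimes\det .
\end{equation}

\subsection{Results}
In even dimension we use the bijection (L1) with $c=-1$ for $U$ and $c=1$ for $V$.

\begin{thm}[Theorem A]\label{thmA}
Let $\pi$ be an irreducible supercuspidal representation of $\Ort(U)$ with parameter $(\phi,\eta)$, and let $a=a(\rho,\pi)$.
\begin{enumerate}[(i)]
\item The smallest level $\alpha_0$ with $\Theta_{\alpha_0}(\pi)\neq0$ is $a+2$ in one tower and $-a$ in the other.
\item $\Theta_\alpha(\pi)$ is irreducible for $\alpha\geq\alpha_0$, and it is supercuspidal exactly when $\alpha=\alpha_0$.
\item The parameter $(\phi',\eta')$ of $\Theta_{\alpha_0}(\pi)$ has $\phi'=\phi+\rho S_{\alpha_0}$. If $x$ contains no summand $\rho S_i$, then
\[
\eta'(x)=\begin{cases}\eta(x),&\alpha_0\text{ odd},\\ \eta(x)\,\varepsilon(x,\rho),&\alpha_0\text{ even}.\end{cases}
\]
If $\rho S_1$ occurs in both $\phi$ and $\phi'$, then $\eta'(\rho S_1)=-\eta(\rho S_1)$.
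\end{enumerate}
\end{thm}

By (L3), the signs of a supercuspidal representation alternate along the summands $\rho S_i$, and the sign on $\rho S_2$ is $-1$. Thus (iii) determines $\eta'$ if $\alpha_0\neq1$. If $\alpha_0=1$, the remaining value $\eta'(\rho S_1)$ is determined by $V$.

\begin{cor}\label{cor_all}
Every irreducible supercuspidal representation of an orthogonal group is obtained by successive first occurrence lifts, for various $\rho$, from one whose parameter contains only summands $\tau S_i$ with $\dim\tau$ odd.
\end{cor}

\begin{proof}
Suppose that $\pi'$ has parameter $(\phi',\eta')$ and that $\alpha=a(\rho,\pi')\geq1$. Put $\phi=\phi'-\rho S_\alpha$, and define $\eta$ by solving the formulas in (iii). The pair $(\phi,\eta)$ belongs to a supercuspidal $\pi$ with $a(\rho,\pi)=\alpha-2$. By Theorem \ref{thmA} and \eqref{eq_det}, $\pi'$ is a first lift of $\pi$ or of $\pi\otimes\det$. Now use induction on $\dim\phi'$.
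\end{proof}

\begin{thm}[Theorem B]\label{thmB}
Let $(U,V)$ be admissible of level $\alpha\geq0$, and let $\pi$ be an irreducible representation of $\Ort(U)$.
\begin{enumerate}[(i)]
\item $\Theta_\alpha(\pi)$ has finite length. Its maximal semisimple quotient $\theta_\alpha(\pi)$ is zero or irreducible.
\item Let $\pi_1$ be an irreducible representation of $\Ort(U')$, where $U'$ is a companion of $U$. If $\theta_\alpha(\pi_1)\cong\theta_\alpha(\pi)\neq0$, then $U'\cong U$ and $\pi_1\cong\pi$.
\item For $\beta\gg0$, the lift $\Theta_\beta(\pi)$ in the same tower is irreducible. We have $\theta_\alpha(\pi)\neq0$ if and only if the Langlands data of $\Theta_\beta(\pi)$ contain the singleton segments $\rho\nu^{\frac{\alpha+1}2},\dots,\rho\nu^{\frac{\beta-1}2}$. In that case $\theta_\alpha(\pi)$ is obtained by deleting one copy of each.
\end{enumerate}
\end{thm}

\begin{thm}[Theorem C]\label{thmC}
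Let $(U,V)$ be admissible of level $\alpha\geq0$. Let $\psi$ be an Arthur parameter for $\Ort(U)$ such that $b-a\leq\alpha$ for each summand $\rho\otimes S_a\otimes S_b$. Let $\Pi_\psi$ be the disjoint union of the packets $\Pi_\psi(U')$ over the companions $U'$ of $U$. Then $\Theta_\alpha(\pi)$ is zero or irreducible for each $\pi\in\Pi_\psi$, and
\[
\Pi_{\psi\oplus\rho\otimes S_1\otimes S_\alpha}(V)=\{\Theta_\alpha(\pi):\pi\in\Pi_\psi\}\setminus\{0\}.
\]
For $\alpha\gg0$ no lift vanishes, so $\theta_\alpha$ is a bijection between the two packets.
\end{thm}

\section{Examples}\label{sec_ex}

\begin{exmp}
Let $d=2$ and $\chi=1$. Then $f=0$, and $\Omega_{U,V}$ is the restriction of $\Sigma_{U\oplus V}$. If $U$ and $V$ are anisotropic planes, $\Sigma_{U\oplus V}$ is induced from the representation $\rho\boxtimes1$ of $\SO_4$ or from its Jacquet--Langlands transfer. By Theorem \ref{thmA}, a character of the torus $\SO(U)$ occurs at level $0$ in exactly one tower, which is selected by $\varepsilon(\phi,\rho)$. This is the dichotomy of Tunnell and Saito.
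\end{exmp}

\begin{exmp}
Let $\rho$ be orthogonal, and start from $U=0$. Successive lifts of levels $1,3,\dots,2n-1$ produce the two supercuspidal representations with parameter
\[
\rho S_1+\rho S_3+\dots+\rho S_{2n-1}.
\]
The choice of tower at the first step decides which of the two we get. At each later step the existing signs change, and a new one is added so that they still alternate.
\end{exmp}

\begin{exmp}\label{ex_sharp}
Let $\pi'$ be one of the representations just constructed, with $n=2$. It is its own Aubert dual, so it lies in the packet of $\psi\oplus\rho\otimes S_1\otimes S_1$ for $\psi=\rho\otimes S_1\otimes S_3$. Theorem \ref{thmC}, applied to the tempered parameter $\rho S_3$, shows that $\pi'=\theta_1(\delta)$ for a discrete series representation $\delta$. By Theorem \ref{thmB}, $\pi'$ has no other preimage. But $\Pi_\psi$ consists of the two non-tempered representations $\Sigma_\VV$ with $\dim\VV=3d$. So the conclusion of Theorem \ref{thmC} fails for $\psi$ and $\alpha=1$, where $b-a=\alpha+1$.
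\end{exmp}

\section{Technical results}\label{sec_tech}

In \S\S\ref{subs_small}--\ref{subs_stalks}, $\Sigma$ is any representation of finite length of an orthogonal group $\Ort(\VV)$, and $d$ is a positive integer unrelated to $\rho$.

\subsection{Small representations}\label{subs_small}
We call $\Sigma$ \emph{$d$-small} if $x^d=0$ on every nilpotent orbit that occurs in the local character expansion of a constituent of $\Sigma|_{\SO(\VV)}$. The next lemma adapts the method of \cite{MW1} to inhomogeneous characters.

\begin{lem}\label{lem_van}
Let $\Sigma$ be $d$-small, let $h$ be a grading with $\fg_{1/2}=0$, and let $\varphi\in\fg_{\geq-1}$. If $J_{h,\varphi}(\Sigma)\neq0$, then $\varphi^d\in\End(\VV)$ has no component of weight less than $\frac12-d$.
\end{lem}

\begin{proof}
Take a graded lattice $\Lambda\subset\VV$, and put $L=\varpi^c(\fg\cap\End\Lambda)=\bigoplus L_r$. For sufficiently divisible $n$, let
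\[
L^{(n)}=\bigoplus_r\varpi^{n(1/2-r)}L_r,\qquad K_n=\exp L^{(n)} .
\]
Conjugation by $\varpi^{nh}$ takes $L^{(n)}$ to $\varpi^{n/2}L$, and it takes $\varphi$ into $\varpi^{-n}$ times a fixed bounded set. So if $c$ is large, $K_n$ is a group and $\chi_n(\exp x)=\psi_F(\langle\varphi,x\rangle)$ is a character of it, by the Campbell--Hausdorff formula. Moreover $K_n=\exp L^{(n)}_{>1/2}\cdot\exp L^{(n)}_{<1/2}$.

Let $v\in\Sigma$ have non-zero image in $J_{h,\varphi}(\Sigma)$. For large $n$, the second factor fixes $v$ and lies in $\ker\chi_n$. The $(K_n,\chi_n)$-isotypic projection of $v$ then has the same image as $v$, so this projection has positive trace on $\Sigma$. The character expansion is valid on $K_n$, which is conjugate to a small subgroup. Hence some orbit in the expansion meets $\pm\varphi+(L^{(n)})^\perp$. We obtain $y_n\in(L^{(n)})^\perp$ with $(\varphi+y_n)^d=0$.

Put $Q=|\varpi|^{-1}$. The component of $y_n$ of weight $r$ is $O(Q^{n(1/2+r)})$. The component of $(\varphi+y_n)^d-\varphi^d$ of weight $w$ is a sum of products of $d$ homogeneous factors, of which some number $e\geq1$ come from $y_n$. The other factors have weights $\geq-1$, so the weights of these $e$ factors add up to at most $w+d-e$. Each product is therefore $O(Q^{n(w+d-e/2)})$. This tends to $0$ if $w<\frac12-d$.
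\end{proof}

\subsection{Changing the grading}
For $f\in\fg$, let $\fc(f)$ be its centralizer in $\fg$, and let
\[
\fP(f)=\Big\{\textstyle\sum_{i=0}^{d-1}f^iAf^{d-1-i}:A\in\End(\VV)\Big\}.
\]
If $f^d=0$, then $\VV$ is an $F[t]/(t^d)$-module, and $\fP(f)$ contains every endomorphism that factors through a free module. Indeed, the identity of a free module has the displayed form (Higman's criterion). In particular, $\fP(f)$ contains
\begin{equation}\label{eq_P}
\begin{gathered}
\text{all module maps to or from a Jordan block of size }d,\\
\text{and all non-invertible module maps between blocks of size }d-1 .
\end{gathered}
\end{equation}
If a group acts on a vector space $\mathfrak a$, we write $|\mathfrak a|$ for the character $|\det_{\mathfrak a}|$. We use the normalization
\[
J^f_{h,\varphi}=J_{h,\varphi}\otimes|\fn_h/(\fn_h\cap\fc(f))|^{-1/2}.
\]

Let $h$ and $z$ be commuting gradings. Let $f\in\fg_{-1}$ commute with $z$, and let $\varphi\in f+\fg_{>-1}$. Assume that $\fw=\fg_{1/2}$ is the sum of the parts $\fw^+$ and $\fw^-$ on which $\operatorname{ad}z$ is positive and negative. Put $\fc^\pm=\fc(f)\cap\fw^\pm$. An element $x\in\fw$ acts on $M=J_{h,\varphi}(\Sigma)$ by $T(x)=\psi_F(-\langle\varphi,x\rangle)\exp x$.

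\begin{lem}\label{lem_wall}
Let $\epsilon>0$ be small.
\begin{enumerate}[a)]
\item There is an isomorphism
\[
J^f_{h-\epsilon z,\varphi}(\Sigma)_{\fc^+}\cong J^f_{h+\epsilon z,\varphi}(\Sigma)_{\fc^-}.
\]
It is equivariant for any group that centralizes $f$, normalizes $\fn_h$ and $\fn_{h\pm\epsilon z}$, and fixes the restriction of $\langle\varphi,\cdot\rangle$ to $\fg_{\geq1/2}$.
\item If $\varphi=f$ and $\Sigma$ is $d$-small, then $\fc^\pm\cap\fP(f)$ acts trivially on $M$.
\end{enumerate}
\end{lem}

\begin{proof}
a) The operators $T(x)$ satisfy the Heisenberg relations for the form $\langle f,[x,y]\rangle$ on $\fw$. The subspaces $\fw^\pm$ are isotropic, and the radical is $\fc^++\fc^-$. We have $J_{h\pm\epsilon z,\varphi}(\Sigma)=M_{\fw^\pm}$.

Let $M'=M_{\fc^++\fc^-}$. By the Stone--von Neumann theorem, $v\mapsto(x\mapsto T(x)v)$ identifies $M'$ with $C_c^\infty(\fw^+/\fc^+,M'_{\fw^-})$. Integration then gives $M'_{\fw^+}\cong M'_{\fw^-}\otimes|\fw^+/\fc^+|$, with the stated equivariance. The twist is absorbed by the normalization, because $\fw^-/\fc^-$ is dual to $\fw^+/\fc^+$.

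b) Suppose that $x\in\fc^+\cap\fP(f)$ acts non-trivially. Then $M$ has non-zero coinvariants for a character of $\fw^+$ which is non-trivial on $x$. In other words, there is $\xi\in\fg_{-1/2}$ with negative $z$-weights such that $\langle\xi,x\rangle\neq0$ and $J_{h+\epsilon z,f+\xi}(\Sigma)\neq0$.

The part of $(f+\xi)^d$ of $h$-weight $\frac12-d$ is $\sum f^i\xi f^{d-1-i}$. Its weights for $h+\epsilon z$ are less than $\frac12-d$, so it vanishes by Lemma \ref{lem_van}. Taking the trace against $A\in\End(\VV)$ shows that $\xi$ is orthogonal to $\fP(f)$, a contradiction. For $\fc^-$, replace $z$ by $-z$.
\end{proof}

We apply the lemma along paths $h+tz$, with $h$ integral. The \emph{walls} are the values of $t$ at which the weight $\frac12$ occurs. The assumption on $\fw$ holds at each wall, and $\fn_{h+tz}$ is constant between walls. The first application is a local form of a familiar identity between Fourier coefficients.

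\begin{lem}\label{lem_stages}
Let $\VV=A\otimes E_m\oplus W$ with standard pair $(h_1,f_1)$. Let $h_2$ be an integral grading on $W$, and let $f_2\in\mathfrak o(W)$ have weight $-1$.
\begin{enumerate}[a)]
\item If $J_{h_1,f_1}(\Sigma)=0$, then $J_{h_1+h_2,f_1+f_2}(\Sigma)=0$.
\item If $W=A'\otimes E_m\oplus V$ and $(h_2,f_2)$ is its standard pair, then, as representations of $\Ort(A)\times\Ort(V)$,
\[
J_{h_1+h_2,f_1+f_2}(\Sigma)\cong J_{h_2,f_2}(J_{h_1,f_1}(\Sigma)).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Follow $h_1+th_2$ for $0\leq t\leq1$, with $f=f_1$. Take $\varphi=f_1$ for $t<\frac12$ and $\varphi=f_1+f_2$ for $t\geq\frac12$. The $h_1$-weights of $\fc(f_1)$ are $\leq0$, so $\fc^-=0$ at every wall. Each module along the path is thus a quotient of the preceding one. This gives a).

In b), the elements of $\fc(f_1)$ which connect $W$ with $A\otimes E_m$ have $h_1$-weight $-\frac{m-1}2$, so their weights stay $\leq0$. Hence $\fc^+$ is the part of $\mathfrak o(W)$ of $h_2$-weight $1/2t$. Crossing the walls therefore takes coinvariants under the successive layers of $\fn_{h_2}\cap\mathfrak o(W)$. The last layer is reached at $t=\frac12$, with the character given by $f_2$. These steps can be composed, because for $t<\frac12$ the isomorphisms are equivariant for the parabolic subgroup of $\Ort(W)$ defined by $h_2$. The normalizing characters are trivial on $\Ort(A)\times\Ort(V)$.
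\end{proof}

\subsection{Computing Jacquet modules}\label{subs_stalks}
Let $d$ be even and $\{p,q\}=\{1,d-1\}$. Let $\VV=A\otimes E_p\oplus B\otimes E_q$ with standard pair $(h,f)$, and let $X\subset A$ be totally isotropic. Write $A=X\oplus A_X\oplus X^*$, and put $m=\dim A$, $n=\dim B$, $k=\dim X$.

Let $z$ act by $1$ on $X\otimes E_p$, by $-1$ on $X^*\otimes E_p$, and by $0$ on the rest. Put $h'=h+\frac d2z$. We view $\xi\in\Hom(X,B)$ as a map from the lowest weight space of $X\otimes E_p$ to the highest weight space of $B\otimes E_q$. Subtracting its adjoint, we get an element of $\fg$ of $h'$-weight $-1$, still denoted $\xi$.

Suppose that $Y=\xi(X)$ is totally isotropic. Put $X_0=\ker\xi$, $e=\dim X_0$ and $l=k-e$, and let $Q\subset\GL(X)$ be the stabilizer of $X_0$. The stabilizer of $\xi$ in $\GL(X)\times\Ort(A_X)\times\Ort(B)$ has Levi factor
\[
R=\GL_e\times\GL_l\times\Ort(A_X)\times\Ort(B_Y).
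\]
Take the normalized Jacquet module of $\Sigma$ for the Levi subgroup
\[
\GL_{pe}\times\GL_{dl}\times\Ort(A_X\otimes E_p\oplus B_Y\otimes E_q).
\]
Apply to its three factors the generalized Whittaker functors for the partition $[p^e]$, the partition $[d^l]$, and the standard pair. We call the resulting representation of $R$ simply $M_\xi$. We write $[x,y]$ for the character $\nu^x\otimes\nu^y$ of $\GL_e\times\GL_l$.

\begin{lem}\label{lem_stalk}
Let $\Sigma$ be $d$-small.
\begin{enumerate}[a)]
\item $r_XJ_{h,f}(\Sigma)$ is the space of compactly supported sections of an equivariant sheaf on $\Hom(X,B)$, whose stalk at $\xi$ is $J^f_{h',f+\xi}(\Sigma)\otimes\delta_{P(X)}^{-1/2}$.
\item The stalk vanishes unless $Y$ is totally isotropic. In that case it is isomorphic, as a representation of $R$, to $M_\xi\otimes[s,s']\otimes(\delta_Q\delta_{P(Y)})^{1/2}$, where
\[
2s=(p-1)(m-e)+n,\qquad 2s'=\dim\VV-2pe-dl .
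\]
\end{enumerate}
\end{lem}

\begin{proof}
a) Follow $h+tz$ for $0\leq t\leq\frac d2$. Again $\fc^-=0$ at every wall. By \eqref{eq_P}, the part of $\fc(f)$ with positive $z$-weights is spanned modulo $\fP(f)$ by three pieces:
\[
\textstyle\bigwedge^2X\otimes\mathrm{id},\qquad\Hom(A_X,X)\otimes\mathrm{id},\qquad\Hom(B,X).
\]
The last consists of the maps from the top of $B\otimes E_q$ to the bottom of $X\otimes E_p$, and it has $h$-weight $1-\frac d2$. The three pieces reach weight $\frac12$ at $t=\frac14$, $\frac12$ and $\frac{d-1}2$. By Lemma \ref{lem_wall} b), the rest of $\fc^+$ acts trivially at each wall.

For $t\leq\frac12$ the isomorphisms of Lemma \ref{lem_wall} a) with $\varphi=f$ are $P(X)$-equivariant, so the first two pieces produce $J_{h,f}(\Sigma)_{N(X)}$. This is a smooth representation of the vector group $\Hom(B,X)$, hence the space of sections of a sheaf on the dual space $\Hom(X,B)$ \cite{BZ}. Lemma \ref{lem_wall} a) at $t=\frac{d-1}2$, with $\varphi=f+\xi$, identifies the stalk at $\xi$ with $J^f_{h+tz,f+\xi}(\Sigma)$ for slightly larger $t$. (If $d=2$, the last two pieces are handled at the same wall.)

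There is no wall in $(\frac{d-1}2,\frac d2]$. Such a wall would require an element of $z$-weight $\pm2$ and $h$-weight $1-d$ or $d$, whereas the $h$-weights in those spaces have absolute value at most $p-1$. This proves a).

b) Put $f'=f+\xi$. On the top of $X\otimes E_p$, the map $(f')^d$ is $\pm\xi^*\xi$. By Lemma \ref{lem_van}, the stalk vanishes unless $Y$ is totally isotropic. In that case write $X=X_0\oplus X_1$. The subspace $D=X_1\otimes E_p\oplus Y\otimes E_q$ is totally isotropic and consists of $l$ Jordan blocks of $f'$ of size $d$. The space $\VV$ is the direct sum of the $f'$-stable subspaces
\[
X_0\otimes E_p,\quad D,\quad A_X\otimes E_p,\quad B_Y\otimes E_q,\quad D^*,\quad X_0^*\otimes E_p .
\]
Their $h'$-weights are centered at $\frac d2,\frac p2,0,0,-\frac p2,-\frac d2$.

Let $z'$ act on them by $2,1,0,0,-1,-2$, and follow $h'+tz'$ for $t\geq0$, with $\varphi=f'$. By \eqref{eq_P}, a homogeneous module map between Jordan blocks lies in $\fP(f')$ unless its weight is one of
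\[
0,\quad\pm u,\quad\pm2u,\quad1-\tfrac d2,\quad1-\tfrac d2\pm u,\qquad\text{where }u=\tfrac d2+2t .
\]
None of these equals $\frac12$. So Lemma \ref{lem_wall} gives $J^{f'}_{h',f'}(\Sigma)\cong J^{f'}_{h'',f'}(\Sigma)$, where $h''=h'+tz'$ with $t\gg0$. For such $t$ we have $J_{h'',f'}(\Sigma)\otimes|\fn_{h''}|^{-1/2}=M_\xi$. The stalk is therefore
\[
M_\xi\otimes|\mathfrak a|^{1/2}|\mathfrak b|^{1/2}\delta_{P(X)}^{-1/2},\qquad
\mathfrak a=\fc(f)\cap\fn_{h'},\quad\mathfrak b=\frac{\fc(f')\cap\fn_{h''}}{\fc(f')\cap\fn_{h'}} .
\]

It remains to count. The module maps from a block of size $i_2$ centered at $c_2$ to a block of size $i_1$ centered at $c_1$ have weights
\[
c_1-c_2-\tfrac{|i_1-i_2|}2-i,\qquad0\leq i<\min(i_1,i_2).
\]
Hence $\mathfrak a$ consists of $\frac{p+1}2$ copies of $\Hom(A_X,X)$, one of $\Hom(B,X)$, $\frac{p+1}2$ of $\bigwedge^2X$ and $\frac{p-1}2$ of $\mathrm{Sym}^2X$. Likewise, $\mathfrak b$ consists of $\frac{p-1}2$ copies of $\Hom(A_X,X_0)$, $p$ of $\Hom(Y,X_0)$, $\frac{p+1}2$ of $\Hom(A_X,Y)$, $q$ of $\Hom(B_Y,Y)$, $\frac{q+1}2$ of $\bigwedge^2Y$ and $\frac{q-1}2$ of $\mathrm{Sym}^2Y$. With $m_0=m-2k$ and $x=\frac{p+1}2m_0+n+pk-1$, we get
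\begin{align*}
|\mathfrak a|&=[x,x],\\
|\mathfrak b|&=\left[\tfrac{p-1}2m_0+pl,\ -pe+\tfrac{p+1}2m_0+q(n-l)-1\right],\\
\delta_{P(X)}\delta_Q\delta_{P(Y)}&=[m-e-1,\ m_0+n-2].
\end{align*}
The product of the first two characters divided by the third is $[2s,2s']$.
\end{proof}

\subsection{The kernel is small}
From now on, $d$ is again the degree of $\rho$.

\begin{prop}\label{prop_small}
For every admissible $\VV$, the representation $\Sigma=\Sigma_\VV$ is $d$-small.
\end{prop}

\begin{proof}
We use induction on $b$. Let $m$ be minimal such that $\Sigma$ is $m$-small, and suppose that $m>d$; in particular $b\geq2$. Some $f$ in a maximal orbit has a Jordan block of size $m$, and $J_{h,f}(\Sigma)\neq0$ for every integral $h$ for which $f$ has weight $-1$.

If $m$ is even, the block can be taken to be a totally isotropic subspace $D$. Choose $h$ very large on $D$. Then $r_D\Sigma$ has a non-zero Whittaker module for $\GL(D)$. This contradicts \eqref{eq_jacSigma}, since $Z(b,j)$ is not generic for $j\geq2$.

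So $m$ is odd and $\VV=L\otimes E_m\oplus W$ for a line $L$. By Lemma \ref{lem_stages} a), the Bessel module $\mathcal B(\Sigma)$ is a non-zero representation of $\Ort(W)$. We claim that it is supercuspidal. Apply Lemma \ref{lem_stalk} with $m+1$ in place of $d$, with $(A,p)=(W,1)$ and with $(B,q)=(L,m)$. The stalks at $\xi\neq0$ vanish because $L$ is anisotropic. The stalk at $0$ is a twist of $\mathcal B(r_X\Sigma)$. It vanishes by \eqref{eq_jacSigma}, the induction hypothesis and Lemma \ref{lem_van}.

Thus $\mu(\Sigma,\sigma)\neq0$ for an irreducible supercuspidal $\sigma$. Since $\dim\phi_\sigma<d(b-1)$, the parameter $\phi_\sigma$ does not contain $\rho S_{b-1}$. By \eqref{eq_eps},
\begin{equation}\label{eq_same}
\varepsilon(y,\rho S_b)=\varepsilon(y,\rho S_{b-2})\qquad\text{for all even-dimensional }y\subset\phi_\sigma .
\end{equation}
Let $k$ be as in \eqref{eq_I}. The function $\mu(\cdot,\sigma)$ is additive. The standard modules below are $\det$-invariant, so by (GP) it takes the value $1$ on them if the tempered part is matched with $\sigma$, and $0$ otherwise.

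If $k=0$, then $b=2$ and $\Sigma$ is supercuspidal with $\eta(\rho S_2)=-1$. By \eqref{eq_same}, it is not matched with $\sigma$, a contradiction.

If $k\geq1$, then $\mu(I_\VV,\sigma)=1$ and $\delta_0$ is matched with $\sigma$. We find a proper subrepresentation $I'\subset I_\VV$ with $\mu(I',\sigma)=1$. For $k=1$ take $I'=\delta_\VV$, which is matched with $\sigma$ by \eqref{eq_same} and (L3). For $k\geq2$ take $I'=\delta(\frac{b+1}2-k,\frac{b-1}2)\rtimes\delta_0$. As $\Sigma$ is a quotient of $I_\VV/I'$, we get $\mu(\Sigma,\sigma)=0$, again a contradiction.
\end{proof}

\subsection{Kudla's filtration}

\begin{prop}\label{prop_kudla}
Let $(U,V)$ be admissible of level $\alpha$.
\begin{enumerate}[(i)]
\item Let $Y\subset V$ be totally isotropic of dimension $k$. Then $r_Y\Omega_{U,V}$ has an increasing filtration with successive quotients
\[
\Ind_{Q_j\times P(X)}^{\GL(Y)\times\Ort(U)}\big(Z(\alpha,j)\otimes C_c^\infty(\GL_{k-dj})\otimes\Omega_{U_X,V_Y}\big),\qquad0\leq j\leq k/d .
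\]
Here $Q_j$ is the stabilizer of a subspace of dimension $dj$, and $X\subset U$ is totally isotropic of dimension $k-dj$. The term is zero if there is no such $X$.
\item The same holds with the roles of $U$ and $V$ exchanged, and with $Z(\alpha,j)$ replaced by a representation of $\GL_{dj}(F)$ of exponent $\frac{\alpha+j}2$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop_small} we may apply Lemma \ref{lem_stalk}, whose notation we use. Take $(A,p)=(V,1)$ for (i) and $(A,p)=(U,d-1)$ for (ii). The maps $\xi$ of a given rank with totally isotropic image form one orbit. Filtering by rank, we get pieces compactly induced from the stalks.

Since $p$ is prime to $d$, formula \eqref{eq_jacSigma} shows that $M_\xi=0$ unless $e=dj$. In that case $M_\xi$ is obtained by applying the three Whittaker functors to
\[
Z(b,pj)\otimes Z(b-2pj,l)\otimes\Sigma_{A_X\otimes E_p\oplus B_Y\otimes E_q}.
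\]
The center of $\GL_e\times\GL_l$ acts on the stalk by a character, and it contracts the unipotent radical of the stabilizer of $\xi$. By smoothness, that radical acts trivially.

The $[d^l]$-Whittaker module of the unitary Speh representation is one-dimensional, and $\GL_l$ acts on it by $\chi\circ\det$ \cite{CFGK}. So $\GL_l$ acts on the middle factor by
\[
(\chi\circ\det)\,\nu^{d(l-b+2pj)/2}=(\chi\circ\det)\,\nu^{-s'}.
\]
The power of $\nu$ cancels against $[s,s']$. The character $\chi\circ\det$ cancels against the spinor norm twist. This produces the regular representation $C_c^\infty(\GL_l)$.

In (i), the first factor contributes $Z(b,j)\nu^{\dim U/2}=Z(\alpha,j)$. In (ii), it contributes a representation of exponent $\frac{p(pj-b)}2+s$. Substituting $b=m+\alpha$, $n=m+d\alpha$ and $e=dj$, we find that this equals $\frac{\alpha+j}2$.
\end{proof}

Put $\Theta^i_\alpha(\pi)=H_i(\Ort(U),\Omega_{U,V}\otimes\pi)$, so that $\Theta^0_\alpha=\Theta_\alpha$. These functors vanish for $i\gg0$, uniformly in $\pi$ \cite{SS}.

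\begin{cor}\label{cor_K}
Let $\pi$ have finite length.
\begin{enumerate}[(K1)]
\item $r_Y\Theta_\alpha(\pi)$ has a finite filtration whose pieces are quotients of representations $(Z(\alpha,j)\times\tau)\otimes\Theta_{\alpha-2j}(\pi_1)$. Here $\tau\otimes\pi_1$ is an irreducible subquotient of $r_X\pi$, and $\dim X=\dim Y-dj$. If $\dim Y=dj$, the pieces with $X=0$ make up a quotient isomorphic to $Z(\alpha,j)\otimes\Theta_{\alpha-2j}(\pi)$.
\item Let $\tau$ be irreducible supercuspidal. If $\tau\neq\rho\nu^{(1-\alpha)/2}$, then $r_\tau\Theta_\alpha(\pi)\cong\Theta_\alpha(r_\tau\pi)$. If $\tau=\rho\nu^{(1-\alpha)/2}$ and $r_\tau\pi=0$, then $r_\tau\Theta_\alpha(\pi)\cong\tau\otimes\Theta_{\alpha-2}(\pi)$.
\item Let $\sigma$ be a representation of $\GL_k(F)$ of finite length. Suppose that $k=1$, or that all exponents in its supercuspidal support have absolute value less than $\frac{\alpha+1}2$. Then $\Theta^i_\alpha(\sigma\rtimes\pi)\cong\sigma\rtimes\Theta^i_\alpha(\pi)$. The right side is read as zero if the Witt index of $V$ is less than $k$.
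\end{enumerate}
\end{cor}

\begin{proof}
(K1) follows from Proposition \ref{prop_kudla} (i) and Frobenius reciprocity.

For (K2), project the filtration to the part which is supercuspidal for $\GL(Y)$. Only the piece $j=0$ survives, together with $\rho\nu^{(1-\alpha)/2}\otimes\Omega_{U,V_Y}$ if $\dim Y=d$. All homology groups of the latter piece are $\rho\nu^{(1-\alpha)/2}$-isotypic. Both claims now follow from the long exact sequence.

For (K3), Shapiro's lemma identifies the left side with the homology of $r_X\Omega_{U,V}\otimes\sigma\otimes\pi$ under the Levi factor of $P(X)$. The piece $j=0$ in Proposition \ref{prop_kudla} (ii) gives the right side. If $k=1$, there are no other pieces. In the other case, the piece $j\geq1$ has no homology, because $-\frac{\alpha+j}2$ is not an exponent of $\GL_{dj}$ on the Jacquet module of $\sigma$.
\end{proof}

\section{Theorem A}\label{sec_A}
We use induction on $\dim U$. For $U=0$ we have $\Theta_\alpha(1)=\Sigma_V$, and the theorem follows from \S\ref{subs_kernel}. So let $U\neq0$, and let $\pi$ be irreducible supercuspidal with parameter $(\phi,\eta)$. By (K1),
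\begin{equation}\label{eq_tower}
r_Y\Theta_\alpha(\pi)=\begin{cases}Z(\alpha,j)\otimes\Theta_{\alpha-2j}(\pi),&\dim Y=dj,\\0,&d\nmid\dim Y.\end{cases}
\end{equation}
Thus the first non-zero lift in a tower is supercuspidal, and all later lifts are non-zero.

\begin{lem}\label{lem_nonzero}
In each tower, $\Theta_\alpha(\pi)\neq0$ for $\alpha\gg0$.
\end{lem}

\begin{proof}
Let $U^-$ be $U$ with the opposite form, and put $U^\square=U\oplus U^-$. For large $\alpha$ we can write $V=U^-\otimes E_{d-1}\oplus V'$, where $V'$ contains a totally isotropic $Y$ with $\dim Y=\dim U$. By Lemma \ref{lem_stages} b), $\Omega_{U^\square,V'}$ is an $\Ort(U)$-quotient of $\Omega_{U,V}$. By Proposition \ref{prop_kudla}, $r_Y\Omega_{U^\square,V'}$ contains a non-zero representation induced from the stabilizer of the diagonal in $U^\square$. The group $\Ort(U)$ has a free open orbit on the Lagrangians of $U^\square$, so this representation contains $C_c^\infty(\Ort(U))$. Hence $\pi$ is a subquotient of $\Omega_{U,V}$, and it splits off.
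\end{proof}

\begin{lem}\label{lem_phi}
Let $\pi'$ be an irreducible supercuspidal summand of $\Theta_\alpha(\pi)$, with parameter $(\phi',\eta')$. Then $\alpha\in\{a+2,-a\}$ and $\phi'=\phi+\rho S_\alpha$.
\end{lem}

\begin{proof}
Let $\tau$ be self-dual supercuspidal and $s$ real. Suppose that a representation $\Pi$ satisfies
\begin{equation}\label{eq_Pi}
r_{\tau\nu^s}\Pi=\tau\nu^s\otimes\Theta_\alpha(\pi),\qquad r_{\tau\nu^{-s}}\Pi=0\ \text{ if }s\neq0 .
\end{equation}
We claim that $\tau\nu^s\rtimes\pi'$ is reducible. If not, the map $\Pi\to\tau\nu^s\rtimes\pi'$ given by Frobenius reciprocity is onto. For $s\neq0$ this contradicts the second condition. For $s=0$ it makes $r_\tau(\tau\rtimes\pi')$ semisimple of length two, so that $\dim\End(\tau\rtimes\pi')=2$. This proves the claim.

Let $\tau\neq\rho$ and $s=\frac{a(\tau,\pi)+1}2$. Then $\tau\nu^s\rtimes\pi$ has a constituent $\delta$ whose Jacquet module is $\tau\nu^s\otimes\pi$. By (K2), $\Pi=\Theta_\alpha(\delta)$ satisfies \eqref{eq_Pi}. So $a(\tau,\pi')=a(\tau,\pi)$ by (L4).

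For $\tau=\rho$, take $\Pi=\Theta_{\alpha+2}(\pi)$ and $s=-\frac{\alpha+1}2$. We get $a(\rho,\pi')=|\alpha+1|-1$. The parameters $\phi$ and $\phi'$ differ only in the summands $\rho S_i$, these occur without gaps, and $\dim\phi'-\dim\phi=d\alpha$. Hence $a=\alpha-2$ if $\alpha\geq1$, and $a=-\alpha$ if $\alpha\leq0$. In both cases $\phi'=\phi+\rho S_\alpha$.
\end{proof}

We now set up the see-saw. Write $U=U_1\oplus L$ with $L=\langle\lambda\rangle$ a line, and put $V_1=L\otimes E_{d-1}\oplus V$. The pair $(U_1,V_1)$ is admissible of level $\alpha+1$. By Lemma \ref{lem_stages} b), $\Omega_{U,V}\cong\mathcal B(\Omega_{U_1,V_1})$ as a representation of $\Ort(U_1)\times\Ort(V)$. Counting invariant linear forms on $\Omega_{U,V}\otimes\sigma\otimes\pi'$ in two ways, we obtain
\begin{equation}\label{eq_seesaw}
\dim\Hom(\Theta_\alpha(\pi),\pi')\cdot\mu(\pi,\sigma)\leq\mu(\Theta_{\alpha+1}(\sigma),\pi')
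\end{equation}
for every irreducible representation $\pi'$ of $\Ort(V)$ and every representation $\sigma$ of $\Ort(U_1)$ of finite length.

Restricting matrix coefficients gives a non-zero map $\pi\to C_c^\infty(\Ort(U_1))$, so $\pi|_{\Ort(U_1)}$ has an irreducible quotient. That quotient is a subquotient of a standard module with supercuspidal tempered part $\sigma_0$. By additivity and (GP), $\pi$ and $\sigma_0$ are matched. After twisting $\sigma_0$ by $\det$ if necessary, we have
\[
\mu(\pi,\sigma)=1\qquad\text{for}\qquad\sigma=1\times\dots\times1\rtimes\sigma_0,
\]
where $1$ is the trivial character of $\GL_1(F)$. We fix this $\sigma$. By (K3),
\begin{equation}\label{eq_sigma}
\Theta_{\alpha+1}(\sigma)=1\times\dots\times1\rtimes\Theta_{\alpha+1}(\sigma_0).
\end{equation}
If $\dim U$ is even, (GP) uses $c=-\lambda$ for $U$ and $c=\lambda$ for $V$. Passing to $c=-1$ and $c=1$ multiplies $\eta(x)$ and $\eta'(x)$ by the same sign, so it does not affect the comparisons below.

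\begin{lem}\label{lem_eta}
In the situation of Lemma \ref{lem_phi}, $\eta'$ satisfies the formulas of Theorem \ref{thmA} (iii), with $\alpha$ in place of $\alpha_0$. Moreover, $\pi'$ is the whole supercuspidal part of $\Theta_\alpha(\pi)$.
\end{lem}

\begin{proof}
By \eqref{eq_seesaw} and \eqref{eq_sigma}, $\Theta_{\alpha+1}(\sigma_0)\neq0$. Let $\sigma_0'=\Theta_\gamma(\sigma_0)$ be the first lift in this tower; note that $\gamma\equiv\alpha+1\pmod 2$. By induction, $\sigma_0'$ has parameter $\phi_{\sigma_0}+\rho S_\gamma$ and $\Theta_{\alpha+1}(\sigma_0)$ is irreducible. So in the Grothendieck group $\Theta_{\alpha+1}(\sigma)\leq I$, for a standard module $I$ with tempered part $\sigma_0'$. Since $\mu(\cdot,\pi')$ is additive,
\begin{equation}\label{eq_bound}
\dim\Hom(\Theta_\alpha(\pi),\pi')\leq\mu(I,\pi')\leq1 .
\end{equation}
In particular, $\pi'$ and $\sigma_0'$ are matched. For $x$ common to $\phi$ and $\phi'$, this gives
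\[
\eta'(x)=\eta(x)\,\varepsilon(x,\rho S_{|\gamma|}).
\]
If $x$ contains no $\rho S_i$, then \eqref{eq_eps} yields the stated formula.

Suppose that $\rho S_1$ occurs in both $\phi$ and $\phi'$. Then one of the two parameters also contains $\rho S_3$, with the opposite sign. By matching and \eqref{eq_eps}, $\rho S_2$ occurs in $\phi_{\sigma_0}$ or $\phi_{\sigma_0'}$. This rules out $\gamma=0$, which by induction requires $a(\rho,\sigma_0)=0$. Hence $\varepsilon(\rho S_1,\rho S_{|\gamma|})=-1$, as required.

The formulas determine $\pi'$ up to twist by $\det$, and \eqref{eq_bound} shows that it has multiplicity one. Suppose that $\pi'\not\cong\pi'\otimes\det$ and that both occur. For even $\dim U$, this contradicts \eqref{eq_bound} and the last assertion of (GP). For odd $\dim U$, the two have different central characters. This is impossible because $(-1,-1)=-1\in\Ort(\VV)$ acts on $\Omega_{U,V}$ by a scalar.
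\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Lemmas \ref{lem_nonzero} and \ref{lem_phi}, each tower has a level with a supercuspidal summand, and such a level is $a+2$ or $-a$. If $a=-1$, these two numbers coincide. Otherwise neither equals $1$, so the level determines $\eta'$ by Lemma \ref{lem_eta}, and hence determines the tower by (L1). The two levels then belong to different towers. In all cases each tower has exactly one such level, namely $\alpha_0$. This proves (i) and (iii), and it shows that $\pi'=\Theta_{\alpha_0}(\pi)$ is irreducible.

Let $\alpha>\alpha_0$. Every irreducible subquotient of $\Theta_\alpha(\pi)$ has a Jacquet module with a non-zero part which is supercuspidal for the orthogonal factor. By \eqref{eq_tower} and the above, this can only happen for $\dim Y=d(\alpha-\alpha_0)/2$. That Jacquet module of $\Theta_\alpha(\pi)$ is irreducible, so $\Theta_\alpha(\pi)$ is irreducible.
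\end{proof}

For later use, we note that the minimal non-zero Jacquet module of $\Theta_\alpha(\pi)$ is
\begin{equation}\label{eq_min}
\rho\nu^{\frac{1-\alpha}2}\otimes\rho\nu^{\frac{3-\alpha}2}\otimes\dots\otimes\rho\nu^{-\frac{1+\alpha_0}2}\otimes\Theta_{\alpha_0}(\pi).
\end{equation}

\begin{lem}\label{lem_inj}
Fix $V$ of level $\beta>\dim U+2$. Then $\pi\mapsto\Theta_\beta(\pi)$ is injective on the irreducible supercuspidal representations of the groups $\Ort(U')$, where $U'$ runs over the companions of $U$.
\end{lem}

\begin{proof}
We have $|\alpha_0|<\beta$. By \eqref{eq_min}, $\Theta_\beta(\pi)$ determines $\alpha_0$ and $\pi'=\Theta_{\alpha_0}(\pi)$. By Theorem \ref{thmA} (iii), these determine $(\phi,\eta)$, except for the value $\eta(\rho S_1)$ when $\alpha_0=-1$.

In that case consider $\Pi=\Theta_1(\pi)$, which is determined by $\Theta_\beta(\pi)$ through \eqref{eq_tower}. It embeds in $\rho\rtimes\pi'$, so it is tempered with parameter $\phi'+2\rho$. By \eqref{eq_seesaw} at level $-1$, the lift $T=\Theta_0(\sigma_0)$ is non-zero. By \eqref{eq_min} and (L2), it is tempered with parameter $\phi_{\sigma_0}$. By \eqref{eq_tower} and self-duality, $\Theta_2(\sigma_0)$ is a quotient of $\rho\nu^{1/2}\rtimes T$. So $\Theta_2(\sigma)$ is a quotient of $\rho\nu^{1/2}\times1\times\dots\times1\rtimes T$. Now \eqref{eq_seesaw} at level $1$ shows that $\Pi$ and $T$ are matched. Thus
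\[
\eta_\Pi(\rho S_1)=\varepsilon(\rho S_1,\phi_{\sigma_0})=\eta(\rho S_1).
\]

So $U'$ is determined, and $\pi$ is determined up to twist by $\det$. If $\pi\not\cong\pi\otimes\det$, then $\pi'\not\cong\pi'\otimes\det$ by (L1), since $d$ is even. By \eqref{eq_det}, the two twists then have different lifts.
\end{proof}

\section{Theorem B}\label{sec_B}

\subsection{High lifts}
Let $\cC$ be a finite set of irreducible supercuspidal representations of general linear groups, closed under duality. We call
\begin{equation}\label{eq_princ}
I=\tau_1\times\dots\times\tau_k\rtimes\pi_0
\end{equation}
\emph{principal} if all $\tau_i\in\cC$ and $\pi_0$ is irreducible supercuspidal. Let $\cR(U)$ be the category of representations of $\Ort(U)$ of finite length whose constituents occur in principal representations. Every irreducible object embeds in a principal representation $I$ and is a quotient of $I^\vee$.

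We call a level $\beta$ \emph{large} if $\beta>\dim U+2$ and all exponents in $\cC$ have absolute value less than $\frac{\beta-1}2$.

\begin{prop}\label{prop_high}
Fix $V$ of large level $\beta$. The functor $\Theta=\Theta_\beta$ is exact on $\cR(U)$ and takes irreducible representations to irreducible ones. It is injective on the irreducible objects of the categories $\cR(U')$, where $U'$ runs over the companions of $U$.
\end{prop}

\begin{proof}
\textbf{Step 1: exactness.} Let $I$ be as in \eqref{eq_princ}. Since $\pi_0$ is projective, (K3) gives
\[
\Theta(I)=\tau_1\times\dots\times\tau_k\rtimes\Theta(\pi_0),\qquad\Theta^i(I)=0\quad(i>0).
\]
Suppose that $\Theta^{i+1}$ vanishes on $\cR(U)$, with $i>0$. For irreducible $\pi\subset I$, the exact sequence $\Theta^{i+1}(I/\pi)\to\Theta^i(\pi)\to\Theta^i(I)$ gives $\Theta^i(\pi)=0$. Hence $\Theta^i$ vanishes on $\cR(U)$. By descending induction, $\Theta$ is exact. Since $\Theta(\pi_0)$ is irreducible by Theorem \ref{thmA}, $\Theta$ preserves finite length, and $\Theta(I^\vee)\cong\Theta(I)^\vee$.

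\medskip
\noindent\textbf{Step 2:} for $\pi\in\cR(U')$ and principal $I\in\cR(U)$,
\begin{equation}\label{eq_hom}
\dim\Hom(\Theta(\pi),\Theta(I))=\dim\Hom(\pi,I),
\end{equation}
where the right side is zero if $U'\not\cong U$.

The left adjoint of $\tau\rtimes(\cdot)$ is $\pi\mapsto(r_\tau\pi\otimes\tau^\vee)_{\GL}$. For $\tau\in\cC$, it commutes with $\Theta$ by (K2). We may therefore assume that $I=\pi_0$. For the supercuspidal part of $\pi$, the claim is Lemma \ref{lem_inj}.

It remains to show that $\Hom(\Theta(\pi),\Theta(\pi_0))=0$ when $\pi$ is irreducible and not supercuspidal. Such a $\pi$ is a quotient of some $\tau\rtimes\pi_1$ with $\tau\in\cC$. A non-zero map would give $\tau\rtimes\Theta(\pi_1)\twoheadrightarrow\Theta(\pi_0)$, and by duality $r_{\tau^\vee}\Theta(\pi_0)\neq0$. This contradicts (K2).

\medskip
\noindent\textbf{Step 3: conclusion.} By \eqref{eq_hom}, the exact functor $\Theta$ kills no irreducible object, so it is faithful. By \eqref{eq_hom} again, every map $\Theta(\pi)\to\Theta(I)$ has the form $\Theta(g)$.

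Let $\pi\subset I$ be irreducible, and let $\Pi$ be an irreducible quotient of $\Theta(\pi)$. Then $\Pi$ is a quotient of $\Theta(I^\vee)$, so it embeds in $\Theta(I)$. The composite
\[
\Theta(\pi)\twoheadrightarrow\Pi\hookrightarrow\Theta(I)
\]
equals $\Theta(g)$ for a non-zero map $g:\pi\to I$. As $g$ is injective, so is $\Theta(g)$. Thus $\Theta(\pi)=\Pi$.

Finally, let $\pi_1$ be irreducible with $\Theta(\pi_1)\cong\Theta(\pi)$. By \eqref{eq_hom}, $\pi_1$ is a representation of $\Ort(U)$, and the composite $\Theta(\pi_1)\cong\Theta(\pi)\subset\Theta(I)$ equals $\Theta(g)$. The map $\pi_1\to I/\pi$ induced by $g$ is killed by $\Theta$, so it is zero. Hence $\pi_1\cong\pi$.
\end{proof}

\subsection{Descent}
Let $\beta>\alpha\geq0$ have the same parity, and put
\[
Z=Z\big(\beta,\tfrac{\beta-\alpha}2\big)=\zeta(u,-\tfrac{\alpha+1}2),\qquad u=\tfrac{1-\beta}2 .
\]
The following observation appears in the proof of \cite[Corollary A.6]{BH}.

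\begin{lem}\label{lem_socle}
Let $\pi'$ be irreducible, with no $\rho\nu^{\pm(\beta+1)/2}$ in its supercuspidal support. Then $Z\rtimes\pi'$ has irreducible socle. Its Langlands data are those of $\pi'$ together with the singletons $\rho\nu^{\frac{\alpha+1}2},\dots,\rho\nu^{\frac{\beta-1}2}$.
\end{lem}

\begin{proof}
Embed $\pi'$ in the dual $\Delta_1\times\dots\times\Delta_r\rtimes T$ of its standard module. We may sort the segments $\Delta_i$ by increasing lower endpoint, since this orders linked segments in the same way as their midpoints do. Recall that $\zeta(x,y)$ commutes with $\Delta_i$ unless the two segments are juxtaposed \cite[Lemma 1.1]{BH}.

Let $y\geq u$ with $y-u\in\mathbb Z$, and let $\Delta$ be the product of the $\Delta_i$ with lower endpoint less than $y$. None of these is juxtaposed with $[u,y]$ or $[u,y-1]$. So
\[
\zeta(u,y)\times\Delta\cong\Delta\times\zeta(u,y)\hookrightarrow\Delta\times\zeta(u,y-1)\times\rho\nu^y\cong\zeta(u,y-1)\times\Delta\times\rho\nu^y .
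\]
Repeating this, we embed $Z\rtimes\pi'$ in the product in which the singletons of $Z$ are inserted in their sorted positions. Their exponents are negative because $\alpha\geq0$. This product is therefore the dual of a standard module with the stated data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Choose $\cC$ so that $\pi\in\cR(U)$ and, for (ii), $\pi_1\in\cR(U')$. Let $\beta>\alpha$ be large. By Proposition \ref{prop_high}, $\Theta_\beta(\pi)$ is irreducible. By (K1), there is a surjection
\begin{equation}\label{eq_surj}
r_Y\Theta_\beta(\pi)\twoheadrightarrow Z\otimes\Theta_\alpha(\pi).
\end{equation}
So $\Theta_\alpha(\pi)$ has finite length. For irreducible $\pi'$, Frobenius reciprocity gives
\[
\Hom(\Theta_\alpha(\pi),\pi')\hookrightarrow\Hom(\Theta_\beta(\pi),Z\rtimes\pi').
\]
By \eqref{eq_min} and Step 1 above, all exponents in the supercuspidal support of $\Theta_\beta(\pi)$ have absolute value at most $\frac{\beta-1}2$. So if $\pi'$ is a quotient of $\Theta_\alpha(\pi)$, Lemma \ref{lem_socle} applies to it. We conclude that the right side is one-dimensional and that
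\[
\Theta_\beta(\pi)=\operatorname{soc}(Z\rtimes\pi').
\]
This representation determines $\pi'$ by Lemma \ref{lem_socle}, and it determines $U$ and $\pi$ by Proposition \ref{prop_high}. This proves (i), (ii) and one direction of (iii).

Conversely, suppose that the Langlands data of $\Theta_\beta(\pi)$ contain the singletons, and let $\pi'$ be obtained by deleting them. By Lemma \ref{lem_socle}, there is a non-zero map $r_Y\Theta_\beta(\pi)\to Z\otimes\pi'$. We claim that it vanishes on the pieces of (K1) with $X\neq0$. Otherwise $Z(\beta,j)\times\tau\twoheadrightarrow Z$ for an irreducible representation $\tau$ of $\GL(X)$ supported in $\cC$. Equivalently, $Z\hookrightarrow\tau\times Z(\beta,j)$. The Jacquet module of $Z$ begins with $\rho\nu^u$, so $\rho\nu^u\in\cC$, which is false for large $\beta$. The map therefore factors through \eqref{eq_surj}, and $\pi'$ is a quotient of $\Theta_\alpha(\pi)$.
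\end{proof}

\section{Theorem C}\label{sec_C}

\subsection{Proof outline}
Let $\cC$ be the set of constituents of the infinitesimal parameter of $\psi$, and fix $V$ of large level $\beta$. We work in Grothendieck groups and modulo twisting by $\det$, which is harmless by \eqref{eq_det}. Packets on the source side are unions over the companions of $U$.

Let $\Phi$ be the conjugate of $\Theta_\beta$ by the Aubert involution:
\[
\Phi(\pi)=\widehat{\Theta_\beta(\hat\pi)} .
\]
By Proposition \ref{prop_high}, $\Phi$ maps irreducible representations injectively to irreducible ones. By (K2) and (K3), it commutes with $\Jac_\tau$ for $\tau\in\cC$, and with induction by representations supported in $\cC$. The advantage of $\Phi$ is that it preserves temperedness. We compute it on tempered packets, extend the result to Arthur packets by linearity, and then lower the level.

\subsection{Tempered packets}
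For irreducible supercuspidal $\pi_0$, we will see that $\Phi(\pi_0)$ is a discrete series representation whose parameter contains $\rho S_\beta$. Let $\kappa(\pi_0)$ be its sign on that summand. For a constituent $\pi$ of \eqref{eq_princ}, put $\kappa(\pi)=\kappa(\pi_0)$.

\begin{lem}\label{lem_temp}
Let $\phi$ be a tempered parameter whose infinitesimal parameter is supported in $\cC$. Then $\Phi$ is a bijection from $\Pi_\phi$ onto $\Pi_{\phi+\rho S_\beta}(V)$, and $\eta_{\Phi(\pi)}(\rho S_\beta)=\kappa(\pi)$.
\end{lem}

\begin{proof}
The summand $\rho S_\beta$ has even dimension and does not occur in $\phi$. By (L1), restriction of characters to $\phi$ is therefore a bijection from $\Pi_{\phi+\rho S_\beta}(V)$ to $\Pi_\phi$. Call a member of the first packet \emph{reduced} if it corresponds to a supercuspidal representation under this bijection.

Let $\pi_0\in\Pi_\phi$ be supercuspidal. By \eqref{eq_min}, the minimal Jacquet module of $\Phi(\pi_0)$ has the single sequence of exponents
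\[
\tfrac{\beta-1}2,\ \tfrac{\beta-3}2,\ \dots,\ \tfrac{\alpha_0+1}2 .
\]
Its partial sums are positive because $|\alpha_0|<\beta$. So $\Phi(\pi_0)$ is a discrete series representation, and its parameter is $\phi+\rho S_\beta$ by Theorem \ref{thmA} and (L2). It is killed by $\Jac_\tau$ for all $\tau\in\cC$, so it is reduced by (L3). Since $\Phi$ is injective, counting shows that every reduced member has the form $\Phi(\pi_0)$.

Now let $\pi'\in\Pi_{\phi+\rho S_\beta}(V)$ be arbitrary. Apply reductions to the summands of $\phi$ for as long as possible. By (L3) and the previous paragraph, applied to the resulting parameter,
\[
\pi'\leq\tau_1\times\dots\times\tau_k\rtimes\Phi(\pi_0)=\Phi(\tau_1\times\dots\times\tau_k\rtimes\pi_0),
\]
with $\tau_i\in\cC$ and $\pi_0$ supercuspidal. The reductions do not change the sign on $\rho S_\beta$. Hence $\pi'=\Phi(\pi)$ for an irreducible $\pi$ with $\kappa(\pi)=\eta_{\pi'}(\rho S_\beta)$.

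Every sequence of exponents of $\pi$ is an initial part of one of $\pi'$. By Casselman's criterion $\pi$ is tempered, and by (L2) it lies in $\Pi_\phi$. The two packets have the same size, so the lemma follows.
\end{proof}

\subsection{Large level}
Define a linear map by $\Phi^\kappa(\pi)=\kappa(\pi)\Phi(\pi)$ for irreducible $\pi$. The sign $\kappa$ is constant on the constituents of a standard module. Apply Lemma \ref{lem_temp} to the tempered parts of standard modules, and use (P2). For every $L$-parameter $\phi$ with the infinitesimal parameter of $\psi$, we obtain
\[
\Phi^\kappa\Big(\sum_{U'}e_{U'}\cT_{U'}(\cS_\phi)\Big)=e_V\,\cT_V(\cS_\phi\otimes\cS_{\rho S_\beta}).
\]
Both sides are linear in $\cS_\phi$. By (P2), we may therefore replace $\cS_\phi$ by $\cS_{\hat\psi}$. Comparing supports by means of (P1) gives
\[
\Phi(\Pi_{\hat\psi})=\Pi_{\hat\psi\oplus\rho\otimes S_\beta\otimes S_1}(V).
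\]
By (P3), $\Theta_\beta$ is a bijection from $\Pi_\psi$ onto $\Pi_{\psi\oplus\rho\otimes S_1\otimes S_\beta}(V)$. This proves Theorem \ref{thmC} for large levels.

\subsection{Lowering the level}
\begin{proof}[Proof of Theorem \ref{thmC}]
Let $V_\gamma$ denote the space of level $\gamma$ in the given tower. We show by descending induction on $\gamma\geq\alpha$ that each $\Theta_\gamma(\pi)$ with $\pi\in\Pi_\psi$ is zero or irreducible, and that
\begin{equation}\label{eq_final}
\cT_{V_\gamma}(\cS_\psi\otimes\cS_{\rho\otimes S_1\otimes S_\gamma})=c_\gamma\sum_{\pi\in\Pi_\psi}\pm\,\Theta_\gamma(\pi),\qquad c_\gamma\neq0 .
\end{equation}
For large $\gamma$, this follows from the previous subsection and (P1).

Assume the claim for some $\gamma\geq\alpha+2$, and put $\tau=\rho\nu^{(1-\gamma)/2}$. Then $\tau\not\cong\tau^\vee$. No summand $\rho\otimes S_a\otimes S_b$ of $\psi$ has $b-a=\gamma-1$, so $\Jac_\tau\pi=0$ by (P4). By (K2),
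\[
\Jac_\tau\Theta_\gamma(\pi)=\Theta_{\gamma-2}(\pi),\qquad\Jac_\tau\Theta_{\gamma-2}(\pi)=0 .
\]
If $\Theta_{\gamma-2}(\pi)\neq0$, let $\Pi$ be an irreducible quotient of it. Then $\Theta_\gamma(\pi)\hookrightarrow\tau\rtimes\Pi$, and \eqref{eq_jac} gives $\Theta_{\gamma-2}(\pi)=\Pi$. Applying $\Jac_\tau$ to \eqref{eq_final} and using (P4), we get \eqref{eq_final} for $\gamma-2$.

Finally, take $\gamma=\alpha$. By Theorem \ref{thmB}, the non-zero terms on the right of \eqref{eq_final} are pairwise distinct, so none cancel. By (P1), they are exactly the members of $\Pi_{\psi\oplus\rho\otimes S_1\otimes S_\alpha}(V)$.
\end{proof}

\end{document}
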